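\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title[Stable birational types of real cubics]
{Stable birational types of real cubics\\ and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a very general real cubic hypersurface $X$ of dimension $n\geq 3$ with
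disconnected real part, we prove that the primitive Hodge structure of $X$
occurs in every nonsingular projective variety stably birational to $X$ over
$\R$. If $n\not\equiv 1 \bmod 3$, it follows that a nonsingular real cubic
stably birational to $X$ is isomorphic to $X$. We obtain the same invariance of
the Hodge structure for other complete intersections, including some whose real
part is a sphere, and we show that for a positive proportion of the cubics over
$\Q$ the stable birational class determines the zeta function.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be a very general complex cubic threefold. Voisin \cite{V3} has recently
shown that a nonsingular cubic threefold which is stably birational to $X$ is
isomorphic to $X$. Our main purpose is to obtain a result of this kind for real
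cubic hypersurfaces of arbitrarily large dimension; this is
Theorem~\ref{theo cubic}.

Two varieties $X$ and $X'$ over a field $k$ are \emph{stably birational} if
$X\times\PP^a$ and $X'\times\PP^b$ are birational over $k$ for some $a$ and $b$,
and $X$ is \emph{stably rational} if it is stably birational to a point. For real
varieties these words will always refer to $k=\R$. Two questions arise for the
nonsingular hypersurfaces of a given degree and dimension:

-- do they fall into infinitely many stable birational classes?

-- how much of a hypersurface can be recovered from its class?

Over $\C$, Shinder \cite{Shi} proved that two very general hypersurfaces are not
stably birational, as soon as one member of the family is not stably rational
(see also \cite{Sch}). This hypothesis is now known in degree at least $4$, by
the work of Hotchkiss \cite{Ho} and of B\"ohning, von Bothmer, Pirutka and Zhang
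\cite{BBPZ}, and for cubic threefolds, by the work of Engel, de Gaay Fortman and
Schreieder \cite{EGS}. The second question is answered in \cite{V3} for several
families of Fano threefolds; the results given there in higher dimension are
conditional. For cubics of dimension $n\geq 4$ both questions are open. Stably
rational cubics exist in every dimension \cite{TZ}, and it is not known whether
all nonsingular complex cubics of dimension $n$ are stably rational.

Over $\R$ there is one classical invariant, the number of connected components
of the real part $X(\R)$. For a nonsingular cubic it equals $1$ or $2$, and in the
second case $X$ is not stably rational (see \cite[Th.~1.1]{CT}). Cubics with two
components form an open set in the space of real cubics. It contains the
nonsingular small perturbations of
\[
x_0\,(x_1^2+\dots+x_{n+1}^2-x_0^2)=0 .
\]
Their unramified cohomology has been studied by Benoist and Lerbet \cite{BL}.
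We know of no earlier proof that the real cubics of some dimension $n\geq4$
fall into infinitely many stable birational classes.

As in \cite{V3}, we express a stable birational equivalence by means of
correspondences, and we conclude with the generic Torelli theorem of Donagi.
Between these two steps Voisin needs to know that $X_\C$ has no cohomological
decomposition of the diagonal. We replace this by a parity statement for real
correspondences, Theorem~\ref{theo even}, which is proved with equivariant
cohomology and holds even when $X_\C$ is rational.

\subsection{Main results}

By a \emph{complete intersection} we mean a nonsingular variety
\[
X=\{F_1=\dots=F_c=0\}\subset\PP^N
\]
of dimension $n=N-c\geq 3$, where the $F_i$ are forms of degrees $d_i\geq2$. We
leave out the multidegrees $(2)$ and $(2,2)$, for which the monodromy can be
finite. We write
\[
V(X)=H^n(X(\C),\Q)_{\mathrm{prim}}
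\]
for the primitive cohomology with its Hodge structure. A property holds for a
\emph{very general} $X$ if it holds when the coefficients of the $F_i$ lie outside
a countable union of proper algebraic subsets. The real exceptions then form a
set of measure zero.

\begin{theo}\label{theo cubic}
Let $X$ be a very general real cubic hypersurface of dimension $n\geq3$ with
$X(\R)$ disconnected, and let $X'$ be a nonsingular real cubic hypersurface which
is stably birational to $X$. Then $X'$ has dimension $n$ and $V(X')\simeq V(X)$.
\begin{enumerate}
\item If $n\not\equiv1\bmod 3$, then $X'$ is isomorphic to $X$ over $\R$.
\item For every $n$, there are at most countably many such $X'$ up to
isomorphism.
\end{enumerate}
\end{theo}

\noindent
In particular, the real cubics of any dimension $n\geq3$ fall into uncountably
many stable birational classes. The restriction on $n$ in (1) comes only from
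Donagi's theorem. Hypersurfaces of higher degree are covered by
Theorem~\ref{theo torelli}.

The invariance of the Hodge structure holds under an explicit hypothesis. We call
a complete intersection $X$ \emph{non-special} if every element of
$\CH^n(X_\C\times X_\C)$ acts on $V(X)$ as multiplication by a scalar. This is the
case if the coefficients of the $F_i$ are algebraically independent, and also for
most $X$ defined over $\Q$ (Proposition~\ref{prop nonspecial}). We consider two
conditions on a real complete intersection.
\begin{itemize}
\item[(a)] $X(\R)$ has at least two connected components.
\item[(b)] $X(\R)\neq\emptyset$, the degree $d=d_1\cdots d_c$ is divisible by $4$,
the hypersurface $W=\{F_1=0\}$ is nonsingular, and every loop in $W(\R)$ is
contractible in $\PP^N(\R)$.
\end{itemize}

\begin{theo}\label{theo hodge}
Let $X$ be a non-special real complete intersection of dimension $n$ satisfying
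\textup{(a)} or \textup{(b)}. If a nonsingular projective real variety $X'$ is
stably birational to $X$, then $V(X)$ is isomorphic to a direct summand of the
Hodge structure $H^n(X'(\C),\Q)$.
\end{theo}

Condition (b) allows the real part to be connected. Whether connectedness implies
stable rationality in simple families of Fano varieties is the subject of
\cite{CPS}, where counterexamples are constructed over the field of real Puiseux
series. Over $\R$ we get the following.

\begin{cor}\label{cor sphere}
Let $n\geq3$, and fix a multidegree as above with $d$ divisible by $4$. There is a
nonempty Euclidean open set of real complete intersections $X$ of this dimension
and multidegree, with $X(\R)$ diffeomorphic to $S^n$, in which no non-special
member is stably rational.
\end{cor}

\noindent
For very general hypersurfaces the conclusion already follows from \cite{Ho} and
\cite{BBPZ}. The corollary also applies to intersections of $c\geq3$ quadrics,
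the general one of which is rational over $\C$ when $n$ is large with respect
to $c$.

Since non-special varieties exist over $\Q$, the method has arithmetic
consequences. We order integral forms by the size of their largest coefficient.

\begin{theo}\label{theo zeta}
Let $n\geq 3$ and $d\geq3$. Among the integral forms of degree $d$ which define a
nonsingular hypersurface $X\subset\PP^{n+1}_\Q$ with disconnected real part, all
but a set of density zero have the following properties.
\begin{enumerate}
\item If a nonsingular hypersurface $X'\subset\PP^{n+1}_\Q$ of degree $d$ is
stably birational to $X$ over $\Q$, then $X$ and $X'$ have the same zeta function
at every prime where both have good reduction.
\item The equations of all such $X'$ form a thin set in the sense of Serre.
\end{enumerate}
\end{theo}

\noindent
These results say nothing about complex cubics, or about real cubics with
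connected real part.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivariant cohomology and correspondences}\label{sec equiv}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We begin with some standard facts, for which we refer to \cite[\S\S2--3]{MvH} and
\cite[\S1]{BW}. Let $G=\Gal(\C/\R)=\{1,\sigma\}$, and let $Y$ be a nonsingular
projective real variety, integral but not necessarily geometrically integral. We
put
\[
H^i(Y)=H^i(Y(\C),\Z/2),\qquad H^i_G(Y)=H^i_G(Y(\C),\Z/2),
\]
and we write $b(M)$ for the total Betti number modulo $2$ of a space $M$.

The equivariant cohomology of a point is the polynomial ring $\Z/2[\omega]$, with
$\omega$ in degree $1$, and $H^*_G(Y)$ is a finitely generated module over this
ring. The forgetful map $\res$ and the transfer $\tr$ fit into an exact sequence
\begin{equation}\label{eq gysin}
\cdots\to H^i(Y)\xrightarrow{\tr}H^i_G(Y)\xrightarrow{\omega}H^{i+1}_G(Y)
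\xrightarrow{\res}H^{i+1}(Y)\xrightarrow{\tr}\cdots
\end{equation}
They satisfy $\res\circ\tr=1+\sigma$ and $\tr(x\cup\res\alpha)=\tr(x)\cup\alpha$.

The restriction map from $H^*_G(Y)$ to
$H^*_G(Y(\R),\Z/2)=H^*(Y(\R),\Z/2)[\omega]$ is an isomorphism in large degrees. Its
kernel is therefore the torsion submodule $T\subset H^*_G(Y)$, and $H^*_G(Y)/T$ is
free of rank $b(Y(\R))$. In particular, $\omega$ is nilpotent in $H_G^*(Y)$ if and
only if $Y(\R)=\emptyset$.

\begin{lem}\label{lem count}
Consider $\omega$ as an endomorphism of $H^*_G(Y)$. Then
\begin{enumerate}
\item $\dim\bigl(\im(\res)/\res(T)\bigr)=b(Y(\R))$,
\item $2\dim\Ker\omega=b(Y(\C))-b(Y(\R))$,
\item the rank of $1+\sigma$ on $H^*(Y)$ is
$\dim\Ker\omega-\dim(\Ker\omega\cap\im\omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq gysin} we have $\im(\res)\simeq\Coker\omega$, so the quotient in (1)
is the reduction modulo $\omega$ of the free module $H^*_G(Y)/T$. Next, $H^*(Y)$ is
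an extension of $\Ker\omega$ by $\Coker\omega$, and
$\dim\Coker\omega=b(Y(\R))+\dim\Ker\omega$. This gives (2). For (3), note that the
image of $1+\sigma=\res\circ\tr$ is $\res(\Ker\omega)$, and that the kernel of
$\res$ is $\im\omega$.
\end{proof}

We will also need the following classical result, known as Arnold's lemma
(\cite{Ar}, see also \cite{DK}). A dot denotes the intersection pairing.

\begin{lem}\label{lem arnold}
If $Y$ has dimension $r$, then $x\cdot\sigma x=x\cdot[Y(\R)]$ for every
$x\in H^r(Y)$. In particular, $x\cdot\sigma x=0$ if $Y(\R)=\emptyset$.
\end{lem}

Algebraic cycles defined over $\R$ have classes in equivariant cohomology,
compatible with pull-back, push-forward and products. Hence a correspondence
$\Gamma\in\CH^r(Y\times Y')$ induces a map
\[
\Gamma^*\colon H^i_G(Y')\to H_G^{i+2r-2\dim Y'}(Y).
\]
It acts in the same way on the ordinary cohomology of the complex points, and
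modulo $2$ these actions commute with $\omega$, $\res$, $\tr$ and $\sigma$. We
write $\Gamma^t$ for the transpose, and $\Gamma_*=(\Gamma^t)^*$ for the adjoint of
$\Gamma^*$. Composition is normalized by
$(\Gamma'\circ\Gamma)_*=\Gamma'_*\Gamma_*$.

A self-correspondence of a variety $X$ will be called \emph{vertical} if it is
represented by a cycle supported on $D\times X$, for some closed subset
$D\subsetneq X$. The next lemma is well known; compare Voisin's appendix to
\cite{Shi} and \cite[\S3]{V3}.

\begin{lem}\label{lem AB}
Let $X$ and $X'$ be nonsingular projective geometrically integral varieties of
dimensions $n$ and $n'$ over a field $k$. If they are stably birational over $k$,
there are $A\in\CH^{n'}(X\times X')$ and $B\in\CH^n(X'\times X)$ such that
$\Delta_X-B\circ A$ is vertical.
\end{lem}

\begin{proof}
The closure of the graph of a birational map
$X\times\PP^a\dashrightarrow X'\times\PP^b$ and its transpose induce mutually
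inverse isomorphisms on $\CH_0$, over every extension of $k$
\cite[Ex.~16.1.11]{Fu}. So do the projection $X\times\PP^a\to X$ and a constant
section of it, and likewise for $X'$. By composition we get $A$ and $B$ such that
$B\circ A$ acts as the identity on $\CH_0(X_{k(X)})$. Applying this to the generic
point, we see that $\Delta_X-B\circ A$ restricts to zero on the generic fibre of
the first projection. The localization sequence shows that it is vertical.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-special complete intersections}\label{sec ci}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X\subset\PP^N$ be a real complete intersection of dimension $n$. We write $h$
for the class of a hyperplane section, in any of our cohomology theories. By the
Lefschetz theorem, $\Pic X=\Z h$ and $H^*(X(\C),\Z)$ is torsion free. Outside
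degree $n$ this group has a basis consisting of the classes
\[
h^k\in H^{2k}(X(\C),\Z),\qquad l_k\in H^{2n-2k}(X(\C),\Z)\qquad(0\leq k<n/2),
\]
where $l_k\cdot h^k=1$. If $n$ is odd, $V(X)$ is the whole of $H^n(X(\C),\Q)$, and
all terms involving $h^{n/2}$ below should be omitted. If $n$ is even, $h^{n/2}$ is
indivisible and $V(X)$ is its orthogonal complement. In both cases
$\dim V(X)\geq3$.

The module $H^*_G(\PP^N)$ is free over $\Z/2[\omega]$ with basis $1,h,\dots,h^N$.
The cohomology of the pair $(\PP^N(\C),X(\C))$ vanishes in degrees $\leq n$, hence
so does its equivariant cohomology. It follows that
\begin{equation}\label{eq lefschetz}
H^i_G(\PP^N)\to H^i_G(X)
\quad\text{is bijective for $i<n$ and injective for $i=n$.}
\end{equation}
The classes in $H^*_G(X)$ which come from $\PP^N$ will be called \emph{ambient}.

Suppose that $X$ is non-special. For $\Phi\in\CH^n(X\times X)$ we denote by
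$m(\Phi)$ the scalar by which $\Phi^*$ acts on $V(X)$. It is an integer, since
$\Phi^*$ preserves integral cohomology. The map $m$ is a ring homomorphism, and
$m(\Phi^t)=m(\Phi)$ because the intersection form on $V(X)$ is nondegenerate.

\begin{lem}\label{lem scalar}
Let $X$ be non-special and let $\Phi\in\CH^n(X\times X)$.
\begin{enumerate}
\item For $x\in H^n(X)$, the class $\Phi^*x-m(\Phi)x$ is a multiple of $h^{n/2}$.
\item For $\alpha\in H^n_G(X)$, the class $\Phi^*\alpha-m(\Phi)\alpha$ is ambient.
\item Every algebraic class in $H^n(X(\C),\Q)$ is a multiple of $h^{n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The adjoint of $\Phi^*-m(\Phi)$ vanishes on $V(X)$. So $\Phi^*-m(\Phi)$ maps
$H^n(X(\C),\Z)$ into the group of integral classes orthogonal to $V(X)$, which is
$\Z h^{n/2}$. Reduction modulo $2$ gives (1). By (1) and \eqref{eq gysin}, the class
in (2) is the sum of a multiple of $h^{n/2}$ and an element of
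$\omega H^{n-1}_G(X)$, so it is ambient by \eqref{eq lefschetz}. Finally, if $z$ is
the primitive part of an algebraic class, then a nonzero multiple of $z\times z$ is
algebraic. It acts on $V(X)$ with rank one unless $z=0$. This proves (3).
\end{proof}

Let $S$ be the open subset of an affine space over $\Q$ which parametrizes the
equations of the complete intersections of a given dimension and multidegree. Fix
a prime $\ell$, and let $\rho$ be the representation of the arithmetic fundamental
group $\pi_1(S)$ on the $n$-th $\ell$-adic cohomology of the fibres. We use two
known results.

First, the geometric monodromy group is Zariski dense in the symplectic or
orthogonal group of $V(X)$ (\cite[\S4.4]{De}; see \cite[Prop.~4.1, 4.2]{ABPZ}).
Second, for any continuous $\ell$-adic representation of $\pi_1(S)$, there is a
thin subset of $S(\Q)$ outside which the specialized representation of
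$\Gal(\overline\Q/\Q)$ has the same image as $\pi_1(S)$
\cite[\S10.6]{Se}. We call this \emph{Serre's specialization theorem}. The
following argument goes back to Terasoma \cite{Te}.

\begin{prop}\label{prop nonspecial}
The complete intersection $X_s$ is non-special if the coordinates of $s\in S(\C)$
are algebraically independent over $\Q$. It is also non-special for all
$s\in S(\Q)$ outside a thin set.
\end{prop}

\begin{proof}
Let $k$ be the field generated by the coordinates of $s$. In both cases
$\Gal(\overline k/k)$ acts on $H^n(X_s(\C),\Q_\ell)$ through the whole image of
$\rho$, which contains the geometric monodromy group. An element of
$\CH^n(X_{s,\C}\times X_{s,\C})$ has the same cohomology class as a cycle defined
over a finite extension of $k$. Its action therefore commutes with a subgroup of
finite index of the geometric monodromy group. Such a subgroup fixes $h^{n/2}$ and
acts absolutely irreducibly on $V(X_s)\otimes\Q_\ell$, so Schur's lemma applies.
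\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vertical correspondences}\label{sec vertical}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All the results of the introduction will be deduced from the following statement.

\begin{theo}\label{theo even}
Let $X$ be a non-special real complete intersection satisfying \textup{(a)} or
\textup{(b)}. Then $m(\Psi)$ is even for every vertical correspondence
$\Psi\in\CH^n(X\times X)$.
\end{theo}

We treat case (a) here and case (b) in the next section. The components of $X(\R)$
are separated by equivariant classes of degree $n$, by a theorem of Krasnov
\cite{Kr}, and they are not separated by ambient classes, as observed in
\cite[\S2.3]{BL}. We combine these two facts with Lemma~\ref{lem scalar}.

\begin{proof}[Proof of Theorem \ref{theo even} in case \textup{(a)}]
Let $C$ be a connected component of $X(\R)$. It is a closed invariant submanifold
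of codimension $n$ in $X(\C)$, so it has a class $\alpha\in H^n_G(X)$. Since
$\sigma$ acts by $-1$ on the normal bundle of $C$, the restriction of $\alpha$ to a
real point $x$ is $\omega^n$ if $x\in C$, and $0$ otherwise.

Let $\Psi$ be supported on $D\times X$. As $X$ is nonsingular, every component of
$X(\R)$ is Zariski dense, so we can choose real points $x\in C$ and $y\notin C$
outside $D$. The class $\Psi^*\alpha$ vanishes on the complement of $D$, hence at
$x$ and at $y$. By Lemma~\ref{lem scalar},
\[
\Psi^*\alpha=m(\Psi)\alpha+t
\]
with $t$ ambient. The class $t$ has the same restriction to $x$ and to $y$, because
$\PP^N(\R)$ is connected. Therefore $m(\Psi)\omega^n=0$ in $\Z/2[\omega]$, and
$m(\Psi)$ is even.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degrees divisible by four}\label{sec four}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

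In this section $X$ is a real complete intersection satisfying (b), and $T$ is the
torsion submodule of $H^*_G(X)$. We first prove two purely topological results.
They will show that a correspondence which factors through a variety of dimension
$n-2$ acts on $V(X)$ by an even scalar.

\begin{prop}\label{prop vanishing}
The class $h$ lies in $T$. Moreover,
\begin{enumerate}
\item $h^a\omega^b=0$ whenever $a\geq1$ and $2a+b>n$,
\item $l_k\notin\im(\res)$ for $1\leq k<n/2$, whereas $l_0\in\im(\res)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w$ be the generator of $H^1(\PP^N(\R),\Z/2)$. By hypothesis it vanishes on
$W(\R)$. Since the value of $w^{N-1}$ on $W(\R)$ is $d_1$ modulo $2$, the degree
$d_1$ is even. Thus $\PP^N(\R)$ is the union of $U_-=\{F_1\leq0\}$ and
$U_+=\{F_1\geq0\}$, which meet along $W(\R)$. By the Mayer--Vietoris sequence, some
class on $\PP^N(\R)$ restricts to $w$ on $U_-$ and to $0$ on $U_+$. This class is
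$0$ or $w$, so $w$ vanishes on $U_-$ or on $U_+$. Changing the sign of $F_1$ if
necessary, we assume that it vanishes on $U_-$.

We can then choose a $G$-equivariant $C^\infty$ section $s$ of $\cO(1)$ on
$\PP^N(\C)$ which has no zero on $U_-$. In other words,
\begin{equation}\label{eq positive}
F_1>0\quad\text{at every real zero of $s$.}
\end{equation}
The class $h$ is the equivariant Euler class modulo $2$ of $\cO(1)$, and $s$ has no
zero on $X(\R)$. Hence $h$ restricts to zero on $X(\R)$, that is, $h\in T$. After a
small equivariant perturbation away from $\PP^N(\R)$, the restriction of $s$ to
$X(\C)$ is transverse to the zero section. Its zero set $Y\subset X(\C)$ is a closed
manifold of dimension $2n-2$, dual to $h$, on which $G$ acts freely. We claim that
\begin{equation}\label{eq numbers}
\int_{Y/G}t=0\qquad\text{for all } t\in H_G^{2n-2}(\PP^N).
\end{equation}

Let $M=(\PP^N(\C)\setminus\PP^N(\R))/G$. It suffices to show that the class of $Y/G$
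in $H^{2c+2}_c(M,\Z/2)$ is zero. The bundles $\cO(j)$ descend to real vector bundles
of rank $2$ on $M$. A section of a vector bundle on $M$ whose zero set is compact
has an Euler class in $H_c^*(M,\Z/2)$, obtained by pulling back the Thom class. The
squaring map $\cO(j)\to\cO(2j)$ has degree $2$ on each fibre, so it pulls the Thom
class back to zero. Consequently the ordinary Euler class of $\cO(2j)$ vanishes, and
so does the Euler class with compact support of $g^2$, for any section $g$ of
$\cO(j)$ with compact zero set.

The class of $Y/G$ is the Euler class of the section $(s,F_1,\dots,F_c)$. By
\eqref{eq positive}, the section $(s,F_1)$ already has compact zero set in $M$; let
$u\in H^4_c(M,\Z/2)$ be its Euler class. Then the class of $Y/G$ is the product of
$u$ and the ordinary Euler classes of $\cO(d_2),\dots,\cO(d_c)$. It vanishes if one
of $d_2,\dots,d_c$ is even. Otherwise $4$ divides $d_1$, and we put
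$g=(x_0^2+\dots+x_N^2)^{d_1/4}$. By \eqref{eq positive}, the homotopy
\[
\bigl(s,\,(1-\tau)F_1+\tau g^2\bigr),\qquad 0\leq\tau\leq1,
\]
has no real zero, so its zero set in $M\times[0,1]$ is compact. Hence $u$ is the
Euler class of $(s,g^2)$. This is the product of $h$ and the Euler class with
compact support of $g^2$, so $u=0$. This proves \eqref{eq numbers}.

We now prove (2). The class of a real point maps to $l_0$. If $l_k=\res\alpha$ with
$k\geq1$, then $\alpha h^k$ lies in $T$, so its push-forward to the torsion free
module $\Z/2[\omega]$ is zero. But this push-forward is $l_k\cdot h^k=1$.

Finally, suppose that $h^a\omega^b\neq0$ with $a\geq1$ and $2a+b>n$. Since $h\in T$,
we may increase $b$ and assume that $h^a\omega^{b+1}=0$. By \eqref{eq gysin} we then
have $h^a\omega^b=\tr(l_k)$ for some $k<n/2$, and $k\geq1$ because $\tr(l_0)=0$.
Multiplying by $h^{k-1}$ and restricting to $Y$, we find
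\[
\int_{Y/G}h^{a+k-1}\omega^b=\int_{Y/G}\tr(l_kh^{k-1})=\int_Yl_kh^{k-1}
=l_k\cdot h^k=1,
\]
which contradicts \eqref{eq numbers}.
\end{proof}

\begin{lem}\label{lem sphere}
If $b(X(\R))=2$, there is an integral class in $V(X)$ whose reduction $x$ modulo $2$
satisfies $x\cdot\sigma x=1$.
\end{lem}

\begin{proof}
Suppose first that $n$ is even. The manifold $X(\R)$ is a homology sphere modulo
$2$, so it is orientable and has Euler characteristic $2$. Its normal bundle in
$X(\C)$ is isomorphic to its tangent bundle, so its integral class $r$ satisfies
$r\cdot r=\pm2$. If the statement were false, Lemma~\ref{lem arnold} would show that
$r$ pairs evenly with all integral classes in $V(X)$. Their reductions form the
hyperplane of $H^n(X)$ orthogonal to $h^{n/2}$. We would thus have
$r=\varepsilon h^{n/2}+2y$ with $\varepsilon\in\{0,1\}$ and $y$ integral. This gives
$r\cdot r\equiv\varepsilon d\equiv0\bmod4$, a contradiction.

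Now suppose that $n$ is odd. The top Chern class of $X$ is an integral multiple of
$h^n$, so $d$ divides $\chi(X(\C))$, and
\[
b(X(\C))=2(n+1)-\chi(X(\C))\equiv0\bmod4 .
\]
By Lemma~\ref{lem count}(2), $\dim\Ker\omega$ is odd. We compute
$\Ker\omega\cap\im\omega$ degree by degree.

In degrees $<n$ it is zero, by \eqref{eq lefschetz}. In degree $n$, the image of
$\omega$ has the basis $h^a\omega^{n-2a}$ with $0\leq a\leq(n-1)/2$. By
Proposition~\ref{prop vanishing}(1), $\omega$ kills the elements with $a\geq1$, while
$\omega^{n+1}\neq0$. This degree contributes $(n-1)/2$ to the dimension. In degrees
$>n$, Proposition~\ref{prop vanishing}(2) and \eqref{eq gysin} show that
$\Ker\omega$ has the basis $\tr(l_k)$ with $1\leq k\leq(n-1)/2$. These classes lie in
$\im\omega$, because $\res\tr(l_k)=2l_k=0$.

So $\Ker\omega\cap\im\omega$ has the even dimension $n-1$, and by
Lemma~\ref{lem count}(3) the rank of $1+\sigma$ is odd. As $1+\sigma$ vanishes outside
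degree $n$, the bilinear form $(x,y)\mapsto x\cdot(1+\sigma)y$ on $H^n(X)$ has odd
rank, and therefore it is not alternating. Choose $x$ with $x\cdot(1+\sigma)x=1$.
It lifts to an integral class of odd degree, so $x\cdot x=0$ and
$x\cdot\sigma x=1$.
\end{proof}

For the rest of the section we assume in addition that $X$ is non-special. The
next lemma ties together the actions of a correspondence in two different degrees,
in the manner of the connections in the motive of a quadric \cite{Vi}.

\begin{lem}\label{lem connection}
For every $\Phi\in\CH^n(X\times X)$ we have $\Phi^*h=m(\Phi)h$ in $H^2_G(X)$.
\end{lem}

\begin{proof}
The group $H^2_G(X)$ has the basis $h,\omega^2$, and $\Phi^*h$ lies in $T$. Hence
$\Phi^*h=ah$ for some $a\in\Z/2$. The class $h\omega^{n-2}$ is nonzero by
\eqref{eq lefschetz}, and it is killed by $\omega$ by
Proposition~\ref{prop vanishing}. So $h\omega^{n-2}=\tr(p)$ for some $p\in H^n(X)$.
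Using Lemma~\ref{lem scalar}(1) and $\tr(h^{n/2})=0$, we get
\[
a\,h\omega^{n-2}=\Phi^*\tr(p)=\tr(\Phi^*p)=m(\Phi)\,h\omega^{n-2}. \qedhere
\]
\end{proof}

In the next two lemmas, $Z$ is an integral nonsingular projective real variety of
dimension $n-2$. A correspondence $\Gamma\in\CH^{n-1}(Z\times X)$ gives maps
$\Gamma^*\colon H^i_G(X)\to H_G^{i-2}(Z)$ and
$\Gamma_*\colon H^{i-2}_G(Z)\to H^i_G(X)$.

\begin{lem}\label{lem pointless}
If $Z(\R)=\emptyset$, then $m(\Gamma\circ\Gamma^t)$ is even for all
$\Gamma\in\CH^{n-1}(Z\times X)$.
\end{lem}

\begin{proof}
Put $\Phi=\Gamma\circ\Gamma^t$, so that $\Phi^*=\Gamma_*\Gamma^*$. If $b(X(\R))=2$,
take $x$ as in Lemma~\ref{lem sphere}. Applying Lemma~\ref{lem arnold} to $Z$, we
obtain modulo $2$
\[
0=\Gamma^*x\cdot\sigma\Gamma^*x=\Gamma^*x\cdot\Gamma^*\sigma x
=\Phi^*x\cdot\sigma x=m(\Phi).
\]

Otherwise $b(X(\R))>2$. The graded space $\im(\res)/\res(T)$ vanishes in degrees
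$0<i<n$ because $h\in T$, and in degrees $n<i<2n$ by
Proposition~\ref{prop vanishing}(2). Degrees $0$ and $2n$ contribute at most $2$ to
its dimension. By Lemma~\ref{lem count}(1) there is a class $\alpha\in H^n_G(X)$ with
$\res\alpha\notin\res(T)$. Since $H^*_G(Z)$ is a torsion module, $\Phi^*\alpha$ lies
in $T$. So does $h^{n/2}$, and Lemma~\ref{lem scalar}(1) gives
$m(\Phi)\res\alpha\in\res(T)$. Hence $m(\Phi)$ is even.
\end{proof}

\begin{lem}\label{lem factor}
For any $Z$, and for all $\Gamma,\Gamma'\in\CH^{n-1}(Z\times X)$, the integer
$m(\Gamma'\circ\Gamma^t)$ is even.
\end{lem}

\begin{proof}
We have $H^0_G(Z)=\Z/2$, and $\Gamma_*1$ is the class of a divisor on $X$. So we can
define $\delta(\Gamma),\varepsilon(\Gamma)\in\Z/2$ by
\[
\Gamma^*h=\delta(\Gamma),\qquad\Gamma_*1=\varepsilon(\Gamma)h .
\]
Lemma~\ref{lem connection}, applied to $\Gamma'\circ\Gamma^t$ and to its transpose,
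shows that modulo $2$
\[
m(\Gamma'\circ\Gamma^t)=\delta(\Gamma')\varepsilon(\Gamma)
=\delta(\Gamma)\varepsilon(\Gamma').
\]
Suppose that this number is odd. Then $\delta(\Gamma)=\varepsilon(\Gamma)=1$, and the
same formula with $\Gamma'=\Gamma$ shows that $m(\Gamma\circ\Gamma^t)$ is odd. On the
other hand, by Proposition~\ref{prop vanishing}(1) we have in $H^*_G(Z)$
\[
\omega^{n-1}=\Gamma^*(h\omega^{n-1})=0,
\]
so $Z(\R)=\emptyset$. This contradicts Lemma~\ref{lem pointless}.
\end{proof}

It remains to pass from divisors to varieties of dimension $n-2$. Factorizations of
this type were used for decompositions of the diagonal by Voisin \cite{V1} and
Shen \cite{She}.

\begin{proof}[Proof of Theorem \ref{theo even} in case \textup{(b)}]
Since $m$ is additive, we may assume that $\Psi$ is an integral subvariety of
$X\times X$ whose first projection $P$ is not $X$. Choose a prime divisor
$D\supset P$ which is nonsingular at the generic point of $P$; locally it is defined
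by a member of a regular system of parameters of $\cO_{X,P}$. Let
$j\colon\widetilde D\to X$ be a resolution of $D$ which is an isomorphism over the
nonsingular locus. Then $\Psi=(j\times1)_*\widetilde\Psi$ for some
$\widetilde\Psi\in\CH^{n-1}(\widetilde D\times X)$, and
\[
\Psi\circ\Psi^t=\widetilde\Psi\circ\Theta\circ\widetilde\Psi^t,\qquad
\Theta=(j\times j)^*\Delta_X\in\CH_{n-2}(\widetilde D\times\widetilde D).
\]
Resolving the components of a cycle representing $\Theta$, we write
$\Theta=\sum a_i\,(u_i,v_i)_*[Z_i]$, where the $Z_i$ are integral nonsingular
projective real varieties of dimension $n-2$ and $u_i,v_i\colon Z_i\to\widetilde D$
are morphisms. Put $\Gamma_i=(u_i\times1)^*\widetilde\Psi$ and
$\Gamma'_i=(v_i\times1)^*\widetilde\Psi$. Then
$\Psi\circ\Psi^t=\sum a_i\,\Gamma'_i\circ\Gamma_i^t$, and
\[
m(\Psi)^2=\sum a_i\,m(\Gamma_i'\circ\Gamma_i^t)
\]
is even by Lemma~\ref{lem factor}.
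\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable birational equivalence}\label{sec torelli}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem \ref{theo hodge}]
Take $A$ and $B$ as in Lemma~\ref{lem AB}. By Theorem~\ref{theo even}, the integer
\[
m(B\circ A)=1-m(\Delta_X-B\circ A)
\]
is odd, and in particular nonzero. Let $\pi$ be the orthogonal projection of
$H^n(X(\C),\Q)$ onto $V(X)$. The composite of the morphisms of Hodge structures
\begin{equation}\label{eq retract}
V(X)\xrightarrow{\ B^*\ }H^n(X'(\C),\Q)\xrightarrow{\ \pi A^*\ }V(X)
\end{equation}
is multiplication by $m(B\circ A)$, so $V(X)$ is a direct summand of the middle term.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sphere}]
Order the degrees so that $d_1$ is even. Put $q=x_0^2+\dots+x_N^2$ and
\[
F_1=(x_1^2+\dots+x_N^2-x_0^2)\,q^{(d_1-2)/2}.
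\]
For $2\leq i\leq c$, let $F_i$ be $x_iq^{(d_i-1)/2}$ if $d_i$ is odd, and
$x_0x_iq^{(d_i-2)/2}$ if $d_i$ is even. In $\PP^N(\R)$, the form $F_1$ cuts out a
sphere $S^{N-1}$ transversally, and the $F_i$ together cut out a sphere $S^n$
transversally. This remains true after a small perturbation of the coefficients. The
small perturbations for which $W$ and $X$ are nonsingular form a nonempty open set on
which (b) holds. A non-special member is not stably birational to a point, by
Theorem~\ref{theo hodge}.
\end{proof}

\begin{lem}\label{lem iso}
In Theorem~\ref{theo hodge}, suppose that $X$ and $X'$ are nonsingular hypersurfaces
of the same degree. Then $X'$ has dimension $n$, and $B^*$ followed by the orthogonal
projection $\pi'$ onto $V(X')$ is an isomorphism $V(X)\to V(X')$.
\end{lem}

\begin{proof}
The $n$-th Betti number of $X'$ is at least $\dim V(X)>1$, so $\dim X'=n$. By
Lemma~\ref{lem scalar}(3), the map $\pi A^*$ kills the algebraic class $h^{n/2}$ of
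$X'$, so it factors through $\pi'$. By \eqref{eq retract}, $\pi'B^*$ is then injective
on $V(X)$. Its source and target have the same dimension.
\end{proof}

We use Donagi's generic Torelli theorem \cite{Do} in its form for rational Hodge
structures, see \cite[Th.~0.2 and Rem.~0.1--0.4]{V2}. It implies the following. Let
$d\geq 3$ and $n\geq3$, with $d$ not dividing $2(n+2)$. If $X$ is a very general
complex hypersurface of degree $d$ and dimension $n$, then every nonsingular complex
hypersurface $X'$ of the same degree and dimension with $V(X')\simeq V(X)$ is
isomorphic to $X$.

\begin{theo}\label{theo torelli}
Let $X$ be a real hypersurface of degree $d\geq3$ and dimension $n\geq3$ satisfying
\textup{(a)} or \textup{(b)}.
\begin{enumerate}
\item If $X$ is very general and $d$ does not divide $2(n+2)$, then every nonsingular
real hypersurface of degree $d$ which is stably birational to $X$ is isomorphic to
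$X$ over $\R$.
\item If $X$ is non-special, then up to isomorphism at most countably many
nonsingular real hypersurfaces of degree $d$ are stably birational to $X$.
\end{enumerate}
\end{theo}

\begin{proof}
A very general $X$ is non-special by Proposition~\ref{prop nonspecial}. In both cases,
then, Lemma~\ref{lem iso} shows that a hypersurface $X'$ as in the statement has
dimension $n$ and satisfies $V(X')\simeq V(X)$. Recall from \cite{MM} that the
automorphism group of a nonsingular complex hypersurface with $d\geq3$ and $n\geq3$ is
finite, and that it is trivial for a general one.

In case (1), Donagi's theorem gives an isomorphism $X_\C\to X'_\C$. It is unique, so
it equals its complex conjugate and is defined over $\R$.

For (2) we use Griffiths' theorem that the period map of the Kuranishi family of such a
hypersurface is an immersion \cite{Gr}. Thus countably many families over balls, each
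with injective period map, contain all nonsingular complex hypersurfaces of degree $d$
and dimension $n$ up to isomorphism. Over each ball the primitive cohomology is a
constant $\Q$-vector space. It has countably many linear isomorphisms with $V(X)$, and
each of them respects the Hodge filtration at no more than one point of the ball. This
leaves countably many possibilities for $X'_\C$. Each has finitely many real forms,
since its automorphism group is finite.
\end{proof}

Theorem~\ref{theo cubic} is the case $d=3$ of Lemma~\ref{lem iso} and
Theorem~\ref{theo torelli}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The zeta function}\label{sec zeta}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The isomorphism of Lemma~\ref{lem iso} comes from a correspondence defined over the
same field as the stable birational equivalence. It can therefore be used in
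$\ell$-adic cohomology as well.

\begin{proof}[Proof of Theorem \ref{theo zeta}]
The forms defining a nonsingular hypersurface with disconnected real part make up an
open semialgebraic cone. It is nonempty: perturb the product of a definite form with
the equations of a sphere and a disjoint hyperplane if $d$ is odd, or of two disjoint
spheres if $d$ is even. So its integral points have positive density. The integral
points of a thin set have density zero \cite[Ch.~13]{Se}. By
Proposition~\ref{prop nonspecial}, it is enough to prove (1) and (2) for non-special
$X$.

Let $X'$ be as in (1), and apply Lemma~\ref{lem AB} with $k=\Q$. The isomorphism
$\pi'B^*$ of Lemma~\ref{lem iso}, tensored with $\Q_\ell$, commutes with
$\Gal(\overline\Q/\Q)$ for every prime $\ell$. The rest of the $\ell$-adic cohomology
of $X$ and of $X'$ is spanned by the powers of $h$. Hence the cohomology groups of $X$
and $X'$ are isomorphic Galois representations in every degree. Now (1) follows from
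smooth proper base change and the trace formula.

For (2), let $\rho_X$ be the Galois representation on the $n$-th $\ell$-adic cohomology
of $X$. View it as a representation of $\pi_1(S)$ which is trivial on the geometric
fundamental group, and apply Serre's specialization theorem to $\rho\oplus\rho_X$. For
$s\in S(\Q)$ outside a thin set, some element of $\Gal(\overline\Q/\Q)$ then acts
trivially on the $n$-th cohomology of $X$ and nontrivially on that of $X_s$. By the
previous paragraph, such an $X_s$ is not stably birational to $X$ over $\Q$.
\end{proof}

\end{document}
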